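\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage{hyperref}
\title{Generic subgroups of groups with positive rank gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\defeq}{\coloneqq}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RG}{\mathrm{RG}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ncl}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\maketitle

\begin{abstract}
We show that a finitely generated pro-$p$ group which has positive rank gradient, or satisfies the generalized Golod--Shafarevich condition, is SQ-universal: every countably based pro-$p$ group embeds into one of its quotients. In fact, a generic tuple of elements near the identity generates a free pro-$p$ group, each normal subgroup of which is cut out by a normal subgroup of the ambient group. We also show that every finitely generated profinite group with positive rank gradient has a dense abstract free subgroup. These results strengthen a theorem of Zelmanov, and answer questions of Ershov and of Nikolov.
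\end{abstract}

\section{Introduction}

In a nonabelian free group, the number of generators of a finite index subgroup grows linearly with the index. In this work we ask how much of the behavior of free groups is forced on a profinite group by such growth alone. Subgroups are closed and generation is topological, unless we use the word `abstract'. We write $d(\Gamma)$ for the least number of generators of $\Gamma$, and $U \leq_o \Gamma$ (or $U \lhd_o \Gamma$) for an open (normal) subgroup. The \textit{\textbf{rank gradient}} of a finitely generated profinite group $\Gamma$ is
\begin{equation}
\RG(\Gamma) \defeq \inf_{U \leq_o \Gamma} \frac{d(U)-1}{[\Gamma : U]}.
\end{equation}

Shusterman \cite{S1} proposed linear growth of the number of generators as a general setting for theorems on the subgroups of free groups, and determined commensurators of finitely generated subgroups in this setting. The results of \cite{S1}, and of the later works \cite{S2, GGK}, put restrictions on subgroups. We go in the opposite direction, and produce subgroups and quotients.

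Our method applies to a second class of pro-$p$ groups as well. Let $F$ be the free pro-$p$ group on a finite set $X$, and assign a weight $w(x) \in (0,1)$ to each $x \in X$. The weight of a monomial in the variables $x - 1$ is the product of the weights of its letters. For $1 \neq f \in F$, let $w(f)$ be the largest weight of a monomial occurring in the power series $f - 1 \in \F_p[[F]]$. A pro-$p$ group is \textit{\textbf{generalized Golod--Shafarevich}} if it has a presentation $\langle X \mid R \rangle$ such that, for some choice of weights,
\begin{equation} \label{GSEq}
\sum_{x \in X} w(x) - \sum_{r \in R} w(r) > 1.
\end{equation}
Equal weights give the usual Golod--Shafarevich groups, such as those with $d \geq 2$ as their least number of generators and fewer than $d^2/4$ relations.

\begin{theorem} \label{FirstRes}
Let $p$ be a prime number, and let $\Gamma$ be a finitely generated pro-$p$ group that has positive rank gradient, or is generalized Golod--Shafarevich. Then $\Gamma$ is SQ-universal: every countably based pro-$p$ group embeds into a quotient of $\Gamma$.
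\end{theorem}

For Golod--Shafarevich groups, this settles a problem from the list that concludes Ershov's survey \cite{Er}. Since free pro-$p$ groups are projective, it contains Zelmanov's theorem \cite{Z}, \cite[Theorem 7.1]{Er} that these groups have nonabelian free pro-$p$ subgroups. Our proof is independent of Zelmanov's. For pro-$p$ groups with positive rank gradient, the closest earlier result is Nikolov's construction \cite{N} of a dense abstract free subgroup.

Let us mention two cases. Every finitely generated nonprocyclic subgroup of a pro-$p$ group with a hereditarily linearly increasing rank, in the sense of \cite{S1}, has positive rank gradient, and is thus SQ-universal. Next, let $k$ be a number field with $s$ archimedean places, whose class group has $p$-rank greater than $2 + 2\sqrt{s+1}$. The Galois group of its $p$-class field tower is Golod--Shafarevich (see \cite{Er}). Hence every countably based pro-$p$ group is a subgroup of the Galois group of an unramified $p$-extension of the single field $k$.

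Theorem \ref{FirstRes} comes from a description of the typical subgroup of $\Gamma$. A subgroup $H \leq \Gamma$ has the \textit{\textbf{congruence extension property}} if every normal subgroup of $H$ is the intersection of $H$ with a normal subgroup of $\Gamma$. A property of points of a compact space is \textit{\textbf{generic}} if it holds on a dense $G_\delta$ set.

\begin{theorem} \label{SecondRes}
Let $\Gamma$ be as in Theorem \ref{FirstRes}. Then $\Gamma$ has a free pro-$p$ subgroup of countably infinite rank with the congruence extension property. For every $k \in \mathbb{N}$ there is some $U \leq_o \Gamma$ such that a generic tuple in $U^k$ is a basis of a free pro-$p$ subgroup with the congruence extension property in $\Gamma$. If $k < \RG(\Gamma)$, one can take $U = \Gamma$.
\end{theorem}

Analogues of these statements are known for:
\begin{enumerate}
\item Abstract groups of deficiency at least $2$, which are SQ-universal - \cite{BP}.
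\item Nonelementary hyperbolic groups, which are SQ-universal - \cite{De, Ol}. The route through the congruence extension property is that of \cite{Ol}.
\item Nonabelian free pro-$p$ groups, which are SQ-universal - \cite{LW}.
\end{enumerate}
Both theorems fail for abstract groups, since there are torsion groups that are Golod--Shafarevich (see \cite{Er}), and torsion groups with positive rank gradient \cite{Os, SP}. Also, the hypothesis of Theorem \ref{SecondRes} cannot be relaxed to exponential growth of the graded group algebra, because such growth occurs in just infinite groups \cite{EJ}.

Next, we turn to arbitrary profinite groups. Here closed free subgroups need not exist. Take a free profinite group $F_0$ of rank $2$ and distinct primes $p_i$, and put $F_{i+1} \defeq [F_i,F_i]F_i^{p_i}$. Then $F_0/\bigcap_i F_i$ has rank gradient $1$ and finite Sylow subgroups. Nikolov \cite[Theorem 1]{N} proved that a profinite group with positive rank gradient satisfies no law, and asked \cite[Question 2]{N} whether it contains a nonabelian abstract free subgroup.

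\begin{theorem} \label{ThirdRes}
Let $\Gamma$ be a finitely generated profinite group with positive rank gradient. Then for every $k \in \mathbb{N}$, a generic tuple in $\Gamma^k$ is a basis of an abstract free group. Moreover, $\Gamma$ has a dense abstract free subgroup of infinite rank.
\end{theorem}

The proofs rest on one principle: when the number of generators grows linearly, the sections of deep open subgroups are too large to be annihilated by a fixed element of the group algebra. For pro-$p$ groups we measure size by the weighted rank and index of Ershov and Jaikin-Zapirain \cite{EJ}, which lets us treat both hypotheses at once. The principle then supplies free modules over a given finite subgroup, and we use them to enlarge that subgroup, one central extension at a time. Only Theorem \ref{ThirdRes} depends on the classification of finite simple groups.

\section{Pro-$p$ Groups}

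Throughout this section $p$ is a fixed prime, and vector spaces are finite and over $\F_p$. We write $\Phi(\Gamma)$ for the Frattini subgroup, $\ncl{R}$ for the normal closure of $R$, and $I_H$ for the augmentation ideal of the group algebra of $H$. For an $H$-module $Y$ we put $Y_H \defeq Y/I_HY$.

\subsection{Weights}

The material here is essentially known (see \cite[Sections 2, 3]{EJ}). We need it for finite groups and their modules, where the proofs are short.

\subsubsection{Normed spaces}

A \textit{norm} on a vector space $X$ is a function $\|\cdot\| \colon X \to [0,\infty)$ that vanishes exactly at $0$ and satisfies $\|x+y\| \leq \max\{\|x\|,\|y\|\}$. A subspace $Y$ carries the restricted norm, and $X/Y$ carries the norm $\|x + Y\| \defeq \min_{y \in Y}\|x+y\|$. Let $X_\alpha$ and $X_{<\alpha}$ be the subspaces of vectors of norm at most $\alpha$ and less than $\alpha$. A basis is \textit{adapted} if each $X_\alpha$ is spanned by a part of it. An adapted basis of $Y$ extends to one of $X$, and the added vectors project, with unchanged norms, to an adapted basis of $X/Y$.

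The \textit{weighted dimension}
$$\dim_w X \defeq \int_0^\infty \dim (X/X_\alpha)\, d\alpha$$
is the sum of the norms of the vectors in an adapted basis. We use the following immediate facts freely.
\begin{itemize}
\item $\dim_w X = \dim_w Y + \dim_w X/Y$.
\item $\dim_w X$ is at most the sum of the norms in any spanning set. In particular, $\dim_w (Y+Z) \leq \dim_w Y + \dim_w Z$.
\item If $f$ is linear and $\|f(x)\| \leq c\|x\|$ for all $x$, then $\dim_w f(X) \leq c \dim_w X$. If this holds with $c = 1$ we call $f$ \textit{contracting}.
\end{itemize}

\subsubsection{Valuations}

A \textit{valuation} on a pro-$p$ group $\Gamma$ is a continuous function $w \colon \Gamma \to [0,1)$ that vanishes exactly at $1$ and satisfies
$$w(gh^{-1}) \leq \max\{w(g),w(h)\}, \quad w([g,h]) \leq w(g)w(h), \quad w(g^p) \leq w(g)^p.$$
We call $w(g)$ the weight of $g$, and $\Gamma$ a \textit{valued} group. The subgroups $\Gamma_\alpha \defeq \{g \mid w(g) \leq \alpha\}$, for $\alpha > 0$, are open and normal, and form a base at $1$. Subgroups and quotients are valued by restriction and by taking minima over cosets. A finite valued elementary abelian group is just a normed space with all norms less than $1$.

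Let $Q$ be a finite valued $p$-group. A \textit{base} $y_1, \dots, y_m$ of $Q$ is a union of lifts of bases of the elementary abelian groups $Q_\alpha/Q_{<\alpha}$. Set
$$|Q|_w \defeq \prod_{i=1}^m \big(1 + w(y_i) + \dots + w(y_i)^{p-1}\big), \qquad \ell(Q) \defeq \sum_{i=1}^m w(y_i).$$
If $Q$ is elementary abelian then $\ell(Q) = \dim_w Q$. In general,
\begin{equation} \label{SizeEq}
\max\{1 + \ell(Q), e^{\ell(Q)/2}\} \leq |Q|_w \leq e^{p\ell(Q)}.
\end{equation}
A base of a subgroup $N$ extends to a base of $Q$. If $N$ is normal, the added elements project, with unchanged weights, to a base of $Q/N$, so $|Q|_w = |N|_w|Q/N|_w$. For $H \leq_o \Gamma$ we can therefore define $[\Gamma : H]_w \defeq |\Gamma/U|_w / |H/U|_w$, using any $U \lhd_o \Gamma$ contained in $H$. This index is multiplicative in towers.

For $a \in \F_p[Q]$, let $\|a\|$ be the least $\alpha$ such that $a$ is a linear combination of products $(g_1 - 1) \cdots (g_k - 1)$ with $k \geq 0$ and $w(g_1) \cdots w(g_k) \leq \alpha$. This is a submultiplicative norm, and the norm on $\F_p[Q/N]$ is the quotient of the norm on $\F_p[Q]$. For $A \defeq \F_p[Q]$, we write $\gr A \defeq \bigoplus_\alpha A_\alpha/A_{<\alpha}$ for the associated graded algebra. The next lemma is a form of Jennings' theorem.

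\begin{lemma} \label{JenLem}
Let $Q$ be a finite valued $p$-group, and let $y_1, \dots, y_m$ be a base, listed in any order. Then the monomials $(y_1 - 1)^{e_1} \cdots (y_m - 1)^{e_m}$ with $0 \leq e_i < p$ form an adapted basis of $\F_p[Q]$, with norms $\prod_i w(y_i)^{e_i}$. In particular, $\dim_w \F_p[Q] = |Q|_w$.
\end{lemma}

\begin{proof}
Let $\bar y_i$ be the class of $y_i - 1$ in degree $w(y_i)$ of $\gr \F_p[Q]$. The identities
\begin{gather*}
gh - 1 = (g-1) + (h-1) + (g-1)(h-1), \\
gh - hg = hg([g,h] - 1), \qquad (g-1)^p = g^p - 1
\end{gather*}
show that the $\bar y_i$ generate $\gr \F_p[Q]$, and that their span is closed under commutators and contains each $\bar y_i^p$. So, by the usual straightening, each homogeneous component is spanned by the ordered monomials of that degree. Hence the monomials with $\prod_i w(y_i)^{e_i} \leq \alpha$ span $\F_p[Q]_\alpha$. There are $p^m = |Q|$ monomials in all, so they are linearly independent.
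\end{proof}

It follows that $|Q'|_w \leq |Q|_w$ whenever there is an epimorphism $Q \to Q'$ that does not increase weights.

\subsubsection{Modules}

A \textit{normed $Q$-module} is a $Q$-module $Y$ with a norm such that $\|(g-1)y\| \leq w(g)\|y\|$ for all $g \in Q$, $y \in Y$. Then $\|ay\| \leq \|a\|\|y\|$ for $a \in \F_p[Q]$, and $Q$ acts by isometries. Examples are $\F_p[Q]$, elementary abelian normal sections of a valued group under conjugation, and submodules and quotients of normed modules.

\begin{lemma} \label{NakLem}
Let $E$ be a finite valued $p$-group, let $Y$ be a normed $E$-module, and let $\fa$ be an ideal of $\F_p[E]$. Then $Y$ is generated by elements whose norms sum to $\dim_w Y_E$, and
$$\dim_w \fa Y \leq \dim_w \fa \cdot \dim_w Y_E, \qquad \dim_w Y/\fa Y \leq \dim_w (\F_p[E]/\fa) \cdot \dim_w Y_E.$$
In particular, $\dim_w Y \leq |E|_w \dim_w Y_E$.
\end{lemma}

\begin{proof}
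Lift an adapted basis of $Y_E$ to elements $y_j \in Y$ with the same norms. They generate $Y$ by Nakayama's lemma. Multiplying them by an adapted basis of $\fa$, or of $\F_p[E]/\fa$, gives a spanning set of $\fa Y$, or of $Y/\fa Y$.
\end{proof}

\subsection{Weighted rank gradient}

\subsubsection{Basic properties}

For a finitely generated valued pro-$p$ group $\Gamma$ put $d_w(\Gamma) \defeq \dim_w \Gamma/\Phi(\Gamma)$. This is at most the total weight of any generating set. The weighted Schreier inequality below is due to Ershov and Jaikin-Zapirain \cite{EJ}.

\begin{lemma} \label{SchLem}
Let $\Gamma$ be a finitely generated valued pro-$p$ group, and let $H \leq_o \Gamma$. Then $d_w(H) - 1 \leq [\Gamma : H]_w (d_w(\Gamma) - 1)$. In particular, $d_w(H) \leq [\Gamma : H]_w d_w(\Gamma)$.
\end{lemma}

\begin{proof}
We may assume that $[\Gamma : H] = p$. Extend an adapted basis of $H/\Phi(\Gamma)$ to one of $\Gamma/\Phi(\Gamma)$, and lift it with the same weights to $y_1, \dots, y_k \in H$ and $x \notin H$. With $\alpha \defeq w(x)$ we have $[\Gamma : H]_w = 1 + \alpha + \dots + \alpha^{p-1}$. The group $H$ is generated by $x^p$ and the commutators $[y_j, x, \dots, x]$ in which $x$ occurs $i$ times, for $0 \leq i < p$. Their total weight is at most
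$$\alpha^p + (d_w(\Gamma) - \alpha)[\Gamma : H]_w = 1 + (d_w(\Gamma) - 1)[\Gamma : H]_w. \qedhere$$
\end{proof}

We define the \textit{\textbf{weighted rank gradient}} by
\begin{equation}
\rho_w(\Gamma) \defeq \inf_{U \leq_o \Gamma} \frac{d_w(U) - 1}{[\Gamma : U]_w}.
\end{equation}
By Lemma \ref{SchLem}, the infimum is the limit as $U \lhd_o \Gamma$ shrinks to $1$. It is negative if $\Gamma$ is finite. If $\rho_w(\Gamma) > 0$, then $[U : \Phi(U)]_w \geq 2$ for all $U \leq_o \Gamma$ by \eqref{SizeEq}, so $[\Gamma : U]_w$ and $d_w(U)$ tend to infinity as $U$ shrinks.

Given $U \lhd_o \Gamma$, put $V \defeq U/\Phi(U)$ and $\bar\Gamma \defeq \Gamma/\Phi(U)$, and consider
$$\cM(U) \defeq I_{\bar\Gamma}/I_V I_{\bar\Gamma}.$$
This is a normed $\Gamma/U$-module under left multiplication.

\begin{lemma} \label{MLem}
The map $v \mapsto v - 1$ is an isometric embedding of $\Gamma/U$-modules $V \to \cM(U)$, and
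$$\dim_w \cM(U) = d_w(U) - 1 + [\Gamma : U]_w, \qquad \dim \cM(U) = d(U) - 1 + [\Gamma : U].$$
\end{lemma}

\begin{proof}
The map is additive, and it is equivariant since $g(v-1) = (gvg^{-1} - 1)g$. Extend a base $v_1, \dots, v_k$ of $V$ to a base of $\bar\Gamma$, listing the $v_i$ first, and let $\mu$ run over the nontrivial monomials in the remaining base elements. Then $I_VI_{\bar\Gamma} = I_V^2 \oplus \bigoplus_\mu I_V\mu$ is spanned by monomials. By Lemma \ref{JenLem}, the elements $v_i - 1$ and $\mu$ form an adapted basis of $\cM(U)$, with unchanged norms.
\end{proof}

\begin{proposition} \label{CostProp}
Let $\Gamma$ be a finitely generated valued pro-$p$ group, let $S \subseteq \Gamma$ be countable, and let $R \subseteq \langle S \rangle$. Then
$$\rho_w(\Gamma/\ncl{R}) \geq \rho_w(\Gamma) - \sum_{s \in S} w(s).$$
\end{proposition}

\begin{proof}
Let $U \lhd_o \Gamma$ contain $R$, and put $Q \defeq \Gamma/U$. The Frattini quotient of $U/\ncl{R}$ is $V/Z$, where $Z$ is the submodule of $V = U/\Phi(U)$ generated by $R$. The embedding of Lemma \ref{MLem} takes $Z$ into $\sum_{s \in S} \F_p[Q](s - 1)$. Hence $\dim_w Z \leq |Q|_w \sum_{s \in S} w(s)$.
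\end{proof}

\subsubsection{Positivity}

We check that both hypotheses of Theorem \ref{FirstRes} give a valuation with $\rho_w > 0$. The first case is implicit in \cite{EJ}.

\begin{proposition} \label{GSProp}
Let $\Gamma$ be a generalized Golod--Shafarevich pro-$p$ group. Then $\rho_w(\Gamma) > 0$ for some valuation $w$.
\end{proposition}

\begin{proof}
Let $F,X,R,w$ be as in \eqref{GSEq}. Norm $\F_p[[F]]$ by the largest weight of a monomial that occurs, so that $w(f) = \|f - 1\|$ is a valuation on $F$. Let $U \lhd_o F$, and put $Q \defeq F/U$. Every element of the augmentation ideal of $\F_p[[F]]$ is uniquely of the form $\sum_x a_x(x-1)$, and its norm is $\max_x \|a_x\|w(x)$. Reducing the $a_x$ modulo $U$ defines an epimorphism $\cM(U) \to \F_p[Q]^X$.

Norm the target by $\max_x \|a_x\|w(x)$. The projection $\F_p[[F]] \to \F_p[Q]$ is contracting, and every element of $I_{F/\Phi(U)}$ lifts to $\F_p[[F]]$ without increasing its norm, so our epimorphism is contracting. Thus $\dim_w \cM(U) \geq |Q|_w \sum_x w(x)$, and Lemma \ref{MLem} gives $\rho_w(F) \geq \sum_x w(x) - 1$. Now apply Proposition \ref{CostProp} with $S = R$.
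\end{proof}

For the second case we compare weighted and ordinary dimensions. For a space $Y$ graded by positive real numbers, $\dim_w Y$ is the sum of the degrees of the vectors in a homogeneous basis.

\begin{lemma} \label{ChebLem}
Let $Q$ be a finite valued $p$-group, and let $Y$ be a graded module over $\Lambda \defeq \gr \F_p[Q]$, generated by its component of degree $\beta$. Then
$$\frac{\dim_w Y}{|Q|_w} \geq \beta \, \frac{\dim Y}{|Q|}.$$
\end{lemma}

\begin{proof}
We induct on $|Q|$, the case $Q = 1$ being clear. Let $y \neq 1$ have the least possible weight $\alpha$. Then $y$ is central of order $p$. The class $t \in \Lambda$ of $y - 1$ is central, $t^p = 0$, and $\Lambda/t\Lambda = \gr \F_p[\bar Q]$ for $\bar Q \defeq Q/\langle y \rangle$, by Lemma \ref{JenLem}. The module $Y^{(i)} \defeq t^iY/t^{i+1}Y$ is generated in degree $\beta\alpha^i$, and $\dim Y^{(i)}$ is nonincreasing in $i$. By induction and Chebyshev's sum inequality,
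$$\dim_w Y \geq \beta\frac{|\bar Q|_w}{|\bar Q|} \sum_{i=0}^{p-1} \alpha^i \dim Y^{(i)} \geq \beta \frac{|\bar Q|_w}{|\bar Q|} \cdot \frac{1 + \dots + \alpha^{p-1}}{p} \dim Y = \beta \frac{|Q|_w}{|Q|} \dim Y. \qedhere$$
\end{proof}

\begin{proposition} \label{RGProp}
Let $\Gamma$ be a finitely generated pro-$p$ group, and let $\tau \in (0,1)$. Then $\Gamma$ has a valuation $w$ with $\Gamma_\tau = \Gamma$ and $\rho_w(\Gamma) \geq \tau(1 + \RG(\Gamma)) - 1$.
\end{proposition}

\begin{proof}
Let $D_n$ be the Zassenhaus filtration of $\Gamma$ (see \cite[Chapters 11, 12]{DDMS}), and put $w(g) \defeq \tau^n$ for $g \in D_n \setminus D_{n+1}$. For each finite quotient $Q$ of $\Gamma$, the elements of $\F_p[Q]$ of norm at most $\tau^n$ form the ideal $I_Q^n$. So for $U \lhd_o \Gamma$, the graded module associated to $\cM(U)$ is generated in degree $\tau$. By Lemmas \ref{MLem} and \ref{ChebLem},
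$$1 + \frac{d_w(U) - 1}{[\Gamma : U]_w} \geq \tau \Big(1 + \frac{d(U) - 1}{[\Gamma : U]}\Big) \geq \tau(1 + \RG(\Gamma)). \qedhere$$
\end{proof}

\subsection{Finite subgroups}

Our aim is to find free modules over a finite subgroup $K \leq \Gamma$ among the sections of $\Gamma$. There are none if, say, $K$ contains a nontrivial central element of $\Gamma$. To exclude such obstructions, we measure the normal closure of $z \in \Gamma$ by
$$\sigma_\Gamma(z) \defeq \sup_{U \lhd_o \Gamma} |\ncl{z}U/U|_w.$$
The quantity under the supremum grows as $U$ shrinks, and $\sigma$ does not increase on passing to a quotient of $\Gamma$. In particular, a lower bound on $\sigma_\Gamma(z)$ can be certified in a single finite quotient.

\subsubsection{Action on Frattini quotients}

\begin{proposition} \label{ActProp}
Let $\Gamma$ be a finitely generated valued pro-$p$ group with $\rho \defeq \rho_w(\Gamma) > 0$, and let $z \in \Gamma$ satisfy $\sigma_\Gamma(z) > d_w(\Gamma)/\rho$. Then there is some $c > 0$ such that for all sufficiently small $U \lhd_o \Gamma$, the module $V \defeq U/\Phi(U)$ satisfies
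$$\dim_w (z-1)V \geq c \dim_w V.$$
\end{proposition}

\begin{proof}
Choose $U_0 \lhd_o \Gamma$ with $\sigma \defeq |\ncl{z}U_0/U_0|_w > d_w(\Gamma)/\rho$, and conjugates $z_1, \dots, z_t$ of $z$ that generate $\ncl{z}$ modulo $U_0$. Let $U \leq U_0$, and put $n \defeq [\Gamma : U]_w$ and $H \defeq \langle z_1, \dots, z_t \rangle U$. Then $|H/U|_w \geq \sigma$, so Lemma \ref{SchLem} gives
\begin{equation} \label{dHEq}
d_w(H) \leq d_w(\Gamma)\,n/\sigma.
\end{equation}

The group $\bar V \defeq V/\sum_i (z_i - 1)V$ is a central subgroup of $\bar H \defeq H/\Phi(U)[U,H]$, with quotient $H/U$. Lift a base of $H/U$, ordered by nonincreasing weight, to $y_1, \dots, y_m \in \bar H$ with the same weights. Every $h \in \bar H$ can be written uniquely as
$$h = y_1^{e_1} \cdots y_m^{e_m} \pi(h), \qquad 0 \leq e_i < p, \quad \pi(h) \in \bar V.$$
Only those $y_i$ with $w(y_i) \leq w(h)$ occur, so $w(\pi(h)) \leq w(h)$. Let $T \leq \bar V$ be spanned by all the $\pi([y_i,y_j])$ and $\pi(y_i^p)$. Then $\dim_w T \leq \ell^2 + \ell$, where $\ell \defeq \ell(H/U) \leq 2 \log n$ by \eqref{SizeEq}.

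Modulo $T$, the $y_i$ satisfy a power-commutator presentation of $H/U$, so they generate a complement to $\bar V/T$. Therefore $\pi$ induces a contracting epimorphism $H/\Phi(H) \to \bar V/T$, and $\dim_w \bar V \leq d_w(H) + \ell^2 + \ell$. The spaces $(z_i - 1)V$ are all isometric to $(z-1)V$, so by \eqref{dHEq},
$$t \dim_w (z-1)V \geq \dim_w V - \dim_w \bar V \geq \Big(\rho - \frac{d_w(\Gamma)}{\sigma}\Big) n - 4\log^2 n - 2 \log n.$$
This suffices, as $\dim_w V \leq d_w(\Gamma)n$, and $n \to \infty$ when $U$ shrinks.
\end{proof}

\subsubsection{Ideals}

The next two lemmas concern the group algebra of an elementary abelian group $E$. We write $E$ itself additively.

\begin{lemma} \label{ProdLem}
Let $E$ be a finite valued elementary abelian $p$-group, let $A_1, \dots, A_k \leq E$, and put $s_j \defeq |(A_1 + \dots + A_j)/(A_1 + \dots + A_{j-1})|_w$. Then the ideal $\fa \defeq I_{A_1} \cdots I_{A_k}\F_p[E]$ satisfies
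$$\dim_w \fa \geq |E|_w \prod_{j=1}^k (1 - 1/s_j).$$
\end{lemma}

\begin{proof}
The case $k = 0$ is clear. Put $R \defeq \F_p[E]$, $\fa' \defeq I_{A_2} \cdots I_{A_k}R$ and $\theta \defeq \prod_{j \geq 2}(1 - 1/s_j)$. By induction, applied to $E/A_1$,
$$\dim_w R/(I_{A_1}R + \fa') \leq (1 - \theta)|E|_w/s_1.$$
So by Lemma \ref{NakLem}, $R = \fa' + \sum_l \F_p[A_1]r_l$ for some $r_l$ with $\sum_l \|r_l\| \leq (1-\theta)|E|_w/s_1$. Hence $I_{A_1}R = \fa + \sum_l I_{A_1}r_l$. As $\dim_w I_{A_1} = s_1 - 1$ and $\dim_w I_{A_1}R = (1 - 1/s_1)|E|_w$, we get $\dim_w \fa \geq (1 - 1/s_1)\theta|E|_w$.
\end{proof}

\begin{lemma} \label{DispLem}
Let $K$ be a finite valued $p$-group, and let $c \in (0,1)$. There is some $\gamma > 0$ with the following property. Let $E$ be a normed $K$-module with all norms less than $1$, such that $\dim_w E \geq 4|K|^2/c$ and $\dim_w (z-1)E \geq c\dim_w E$ for all $1 \neq z \in K$. Then $\F_p[E]$ has ideals $\fa, \fb$ such that every $1 \neq z \in K$ maps $\fa$ into $\fb$, and
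$$\dim_w (\fa + \fb)/\fb \geq \gamma |E|_w.$$
\end{lemma}

\begin{proof}
Let $z_1, \dots, z_k$ be the nontrivial elements of $K$. We choose vectors $a_1, a_2, \ldots \in E$ in $k$ rounds, ending a round as soon as the norms of the vectors chosen in it sum to at least $1$. Let $E_i$ be the $K$-submodule generated by $a_1, \dots, a_i$. The norms chosen in each round sum to less than $2$, so at all times
$$\dim_w E_i \leq 2|K|^2 \leq \tfrac{c}{2}\dim_w E.$$
Suppose that $a_i$ is to be chosen in round $j$, and put $E' \defeq E/E_{i-1}$. Then $\dim_w (z_j - 1)E' \geq \frac{c}{2} \dim_w E \geq \frac{c}{2}\dim_w E'$, so there is some $0 \neq \bar a \in E'$ with
\begin{equation} \label{EffEq}
\tfrac{c}{2}\|\bar a\| \leq \|(z_j - 1)\bar a\| < \|\bar a\|.
\end{equation}
Here the strict inequality holds because $w(z_j) < 1$. Let $a_i$ be a lift of $\bar a$ with the same norm, and put $b_i \defeq z_ja_i$. The $E_i$ strictly increase, so every round ends.

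Let $B$ be the span of all the $b_i$. We claim that
\begin{equation} \label{DistEq}
\Big\|a_i + e + \sum_{l \geq i} \lambda_l b_l\Big\| \geq \tfrac{c}{2}\|a_i\| \qquad (e \in E_{i-1}, \ \lambda_l \in \F_p).
\end{equation}
Since $K$ acts by isometries, $b_l$ has the least norm in its coset modulo $E_{l-1}$. Hence $\|x + \lambda b_l\| \geq \|x\|$ for all $x \in E_{l-1}$ and $\lambda \in \F_p$. We may thus discard the terms with $l > i$, starting from the last one. What remains has image $(1 + \lambda_i)\bar a + \lambda_i(z_j - 1)\bar a$ in $E/E_{i-1}$, and \eqref{DistEq} follows from \eqref{EffEq}.

Let $A_j$ be the span of the $a_i$ chosen in round $j$. By \eqref{DistEq}, the distance from $a_i$ to $B + \langle a_1, \dots, a_{i-1} \rangle$ is at least $\frac{c}{2}\|a_i\|$. Summing over round $j$,
$$\dim_w \frac{B + A_1 + \dots + A_j}{B + A_1 + \dots + A_{j-1}} \geq \frac{c}{2}.$$
Put $\fa \defeq I_{A_1} \cdots I_{A_k}\F_p[E]$ and $\fb \defeq I_B\F_p[E]$. As $z_jA_j \leq B$, the element $z_j$ maps $\fa$ into $\fb$. Finally, $\dim_w B \leq 2|K|$, so Lemma \ref{ProdLem} for $E/B$, together with \eqref{SizeEq}, gives the required bound with
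$$\gamma \defeq e^{-2p|K|}\Big(\frac{c}{2+c}\Big)^{|K|}. \qedhere$$
\end{proof}

The following theorem is the heart of the argument. It says that the sum of the elements of $K$ generates almost the entire group algebra as a two-sided ideal.

\begin{theorem} \label{IdealThm}
Let $\Gamma$ be a finitely generated valued pro-$p$ group with $\rho_w(\Gamma) > 0$, and let $K \leq \Gamma$ be a finite subgroup with $\sigma_\Gamma(z) > d_w(\Gamma)/\rho_w(\Gamma)$ for all $1 \neq z \in K$. Put $\nu \defeq \sum_{z \in K} z$, and let $\epsilon > 0$. Then there are $g_1, \dots, g_s \in \Gamma$ such that for all sufficiently small $U \lhd_o \Gamma$,
$$\dim_w \Big( \F_p[\Gamma/U] \Big/ \sum_{i=1}^s \F_p[\Gamma/U]\, \nu g_i \Big) \leq \epsilon [\Gamma : U]_w.$$
\end{theorem}

\begin{proof}
For $U \lhd_o \Gamma$, let $Y(U)$ be the quotient of $\F_p[\Gamma/U]$ by the two-sided ideal generated by $\nu$, and put $f(U) \defeq \dim_w Y(U)/[\Gamma : U]_w$. By Proposition \ref{ActProp}, for all sufficiently small $U$ we can apply Lemma \ref{DispLem} to $E \defeq U/\Phi(U)$, with $c$ and $\gamma$ independent of $U$. Let $\fa,\fb$ be the resulting ideals, and put $Y \defeq Y(\Phi(U))$, so that $Y_E = Y(U)$.

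Since $\nu$ annihilates $Y$, every $y \in \fa Y$ satisfies
$$y = -\sum_{1 \neq z \in K} zy \in \sum_{1 \neq z \in K} (z\fa z^{-1})Y \subseteq \fb Y.$$
Thus $(\fa + \fb)Y = \fb Y$, and Lemma \ref{NakLem} gives
\begin{equation}
\begin{split}
\dim_w Y &= \dim_w \fb Y + \dim_w Y/(\fa + \fb)Y \\
&\leq \big(\dim_w \fb + \dim_w \F_p[E]/(\fa + \fb)\big) \dim_w Y(U) \\
&\leq (1 - \gamma)|E|_w \dim_w Y(U).
\end{split}
\end{equation}
In other words, $f(\Phi(U)) \leq (1-\gamma)f(U)$. Iterating, we find some $U_1 \lhd_o \Gamma$ with $f(U_1) \leq \epsilon$.

Let $g_1, \dots, g_s$ be a transversal for $U_1$ in $\Gamma$. For $U \leq U_1$, the $U_1/U$-coinvariants of the module in the statement are $Y(U_1)$. By Lemma \ref{NakLem}, its weighted dimension is at most $[U_1 : U]_w \dim_w Y(U_1) \leq \epsilon[\Gamma : U]_w$.
\end{proof}

\subsubsection{Free modules}

For the induction that follows, a free $K$-module is not enough: its $K$-fixed vectors must themselves have a large normal closure. We obtain this from a single relation that lowers the weighted rank gradient.

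\begin{proposition} \label{FreeProp}
Let $\Gamma$ be a finitely generated valued pro-$p$ group with $\rho \defeq \rho_w(\Gamma) > 0$, let $\beta \geq 2d_w(\Gamma)/\rho$, and let $\epsilon > 0$. Let $K \leq \Gamma$ be finite, let $U_0 \lhd_o \Gamma$, and suppose that $\sigma_{\Gamma/U_0}(zU_0) > \beta$ for all $1 \neq z \in K$. Put $\nu \defeq \sum_{z \in K} z$. Then there are open normal subgroups $U' \leq U \leq U_0$ of $\Gamma$, with $V \defeq U/U'$ elementary abelian, and some $y \in V$, such that
$$w(y) \leq \epsilon, \qquad \sigma_{\Gamma/U'}(\nu y) > \beta.$$
\end{proposition}

\begin{proof}
Shrinking $U_0$, we may assume that its elements have weight at most $\min\{\epsilon, \rho/2\}$. Let $v_1, \dots, v_t$ generate $U_0$, and put
$$R_j \defeq \ncl{v_1, \dots, v_j}, \qquad \rho_j \defeq \rho_w(\Gamma/R_j).$$
Then $\rho_0 = \rho$ and $\rho_t < 0$, so there is a least $j$ with $\rho_j < \rho$. By Proposition \ref{CostProp}, $\rho_j \geq \rho_{j-1} - w(v_j) \geq \rho/2$. Hence $d_w(\Gamma/R_j)/\rho_j \leq \beta$. Since $\Gamma/U_0$ is a quotient of $\Gamma/R_j$, Theorem \ref{IdealThm} applies to the isomorphic image of $K$ in $\Gamma/R_j$. We apply it with $\theta \defeq (\rho_{j-1} - \rho_j)/3 > 0$ in place of $\epsilon$, and obtain $g_1, \dots, g_s$.

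Take $U \lhd_o \Gamma$ with $R_j \leq U \leq U_0$ and with $U/R_j$ sufficiently small. Put
$$Q \defeq \Gamma/U, \quad n \defeq |Q|_w, \quad U' \defeq \Phi(U)R_{j-1}, \quad V \defeq U/U',$$
and let $v \in V$ be the image of $v_j$. The Frattini quotients of $U/R_{j-1}$ and $U/R_j$ are $V$ and $V/\F_p[Q]v$, so
$$\dim_w V \geq 1 + \rho_{j-1}n, \qquad \dim_w V/\F_p[Q]v \leq 1 + (\rho_j + \theta)n.$$
Therefore $\dim_w \F_p[Q]v \geq 2\theta n$. The map $a \mapsto av$ is contracting, so by the choice of the $g_i$,
$$\dim_w \sum_{i=1}^s \F_p[Q]\, \nu g_i v \geq \theta n.$$
Thus some $y \defeq g_iv$ satisfies $\dim_w \F_p[Q]\nu y \geq \theta n/s$. This exceeds $\beta$ once $U/R_j$ is small enough, because $\rho_j > 0$ forces $n \to \infty$. As $\F_p[Q]\nu y$ is the normal closure of $\nu y$ in $\Gamma/U'$, we conclude by \eqref{SizeEq}.
\end{proof}

\subsection{Generic subgroups}

Free pro-$p$ groups of infinite rank are taken on a basis converging to $1$.

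\begin{theorem} \label{GenThm}
Let $\Gamma$ be a finitely generated valued pro-$p$ group, and let $(\alpha_i)$ be a finite or infinite sequence of positive numbers with $\sum_i \alpha_i < \rho_w(\Gamma)$. Let $F$ be the free pro-$p$ group on $(x_i)$. For $g \in \mathcal{X} \defeq \prod_i \Gamma_{\alpha_i}$, define $\psi_g \colon F \to \Gamma$ by $x_i \mapsto g_i$. Then for a generic $g \in \mathcal{X}$, the map $\psi_g$ is injective, and its image has the congruence extension property.
\end{theorem}

\begin{proof}
For $N \lhd_o F$, let
$$\mathcal{O}_N \defeq \{g \in \mathcal{X} \mid \psi_g^{-1}(U) = N \text{ for some } U \lhd_o \Gamma\}.$$
This set is open, since $\psi_g^{-1}(U)$ depends only on finitely many coordinates of $g$, taken modulo $U$. Every normal subgroup of $F$ is an intersection of open ones, so the conclusion holds for every $g$ lying in all of the countably many $\mathcal{O}_N$. By Baire's theorem, it suffices to show that each $\mathcal{O}_N$ is dense.

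Fix $N$ and $g \in \mathcal{X}$. Let $\epsilon > 0$ be any number that is at most $\alpha_i$ for the finitely many $i$ with $x_i \notin N$. Choose normal subgroups $F = N_0 > N_1 > \dots > N_m = N$ of $F$ with successive indices $p$, and set
$$\beta \defeq \frac{2d_w(\Gamma)}{\rho_w(\Gamma) - \sum_i \alpha_i} > 1.$$
We construct $g^{(j)} \in \mathcal{X}$ and $U_j \lhd_o \Gamma$ such that, with $\psi_j \defeq \psi_{g^{(j)}}$,
\begin{enumerate}
\item[(a)] $g^{(j)}_i \in \Gamma_\epsilon g_i$ for all $i$;
\item[(b)] $\psi_j^{-1}(U_j) = N_j$;
\item[(c)] $\sigma_{\Gamma/U_j}(\psi_j(f)U_j) > \beta$ for all $f \in F \setminus N_j$.
\end{enumerate}
For $j = m$ this gives points of $\mathcal{O}_N$ arbitrarily close to $g$. We start with $g^{(0)} \defeq g$ and $U_0 \defeq \Gamma$.

Given $g^{(j)}$ and $U_j$, put $\Gamma' \defeq \Gamma/\ncl{\psi_j(N_j)}$. The relations lie in the subgroup generated by the $g^{(j)}_i$, so $\rho_w(\Gamma') \geq \rho_w(\Gamma) - \sum_i \alpha_i$ by Proposition \ref{CostProp}. By (b), $\Gamma/U_j$ is a quotient of $\Gamma'$, and the image $K$ of $F$ in $\Gamma'$ is isomorphic to $F/N_j$. By (c), Proposition \ref{FreeProp} applies to $\Gamma'$, $K$ and the image of $U_j$. It gives $U_{j+1} \lhd_o \Gamma$ with $\psi_j(N_j) \leq U_{j+1} \leq U_j$, an elementary abelian subgroup $V \leq U_j/U_{j+1}$ normal in $\Gamma/U_{j+1}$, and some $y \in V$ with $w(y) \leq \epsilon$ and $\sigma_{\Gamma/U_{j+1}}(\nu y) > \beta$.

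In particular $\nu y \neq 0$. Every nonzero left ideal of $\F_p[K]$ contains $\nu$, so $V_0 \defeq \F_p[K]y$ is a free $K$-module. Hence the subgroup $V_0K$ of $\Gamma/U_{j+1}$ is the wreath product $C_p \wr K$. The Kaloujnine--Krasner theorem gives an embedding
$$\iota \colon F/N_{j+1} \to V_0K$$
that lifts the isomorphism $F/N_j \to K$. It maps the central subgroup $N_j/N_{j+1}$ onto the space $\F_p\nu y$ of $K$-fixed vectors.

All elements of $V_0$ have weight at most $\epsilon$, so we can choose $g^{(j+1)}_i \in \Gamma_\epsilon g^{(j)}_i$ mapping to $\iota(x_iN_{j+1})$. If $x_i \in N$ we take $g^{(j+1)}_i \defeq g^{(j)}_i$, which lies in $U_{j+1}$. Then $g^{(j+1)} \in \mathcal{X}$, and (a) holds. Modulo $U_{j+1}$ the map $\psi_{j+1}$ induces $\iota$, which gives (b). For $f \notin N_j$, condition (c) is inherited from the previous step, since $\psi_{j+1}$ and $\psi_j$ agree modulo $U_j$. For $f \in N_j \setminus N_{j+1}$ it holds because $\iota(fN_{j+1})$ is a nonzero multiple of $\nu y$.
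\end{proof}

\begin{proof}[Proof of Theorems \ref{FirstRes} and \ref{SecondRes}]
By Proposition \ref{GSProp}, or by Proposition \ref{RGProp} with $\tau$ close to $1$, there is a valuation with $\rho \defeq \rho_w(\Gamma) > 0$. Theorem \ref{GenThm} with $\alpha_i \defeq 2^{-i-1}\rho$ for $i \geq 1$ gives a free pro-$p$ subgroup $H$ of countably infinite rank with the congruence extension property. Taking $\alpha_1 = \dots = \alpha_k < \rho/k$ gives the assertion on $k$-tuples, with $U = \Gamma_{\alpha_1}$. If $k < \RG(\Gamma)$, choose $\tau$ with $k\tau < \tau(1 + \RG(\Gamma)) - 1$, use the valuation of Proposition \ref{RGProp}, and take $\alpha_i = \tau$.

Finally, every countably based pro-$p$ group is isomorphic to $H/N$ for some $N \lhd H$. Writing $N = H \cap M$ with $M \lhd \Gamma$, we embed $H/N$ into $\Gamma/M$.
\end{proof}

\section{Profinite Groups}

We now prove Theorem \ref{ThirdRes}. Recall that $(d(U)-1)/[\Gamma : U]$ does not increase as $U$ shrinks, so that $d(U) \leq d(\Gamma)[\Gamma : U]$. We write ${}^gv \defeq gvg^{-1}$.

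\subsection{Reductions}

The estimate in the first lemma is a variant of the one used in \cite{S1} to prove faithfulness of coset actions.

\begin{lemma} \label{FCLem}
Let $\Gamma$ be a finitely generated profinite group with positive rank gradient, and let $\Delta$ be the set of elements with finitely many conjugates. Then $\Delta$ is a finite normal subgroup, $\RG(\Gamma/\Delta) > 0$, and every nontrivial conjugacy class of $\Gamma/\Delta$ is infinite.
\end{lemma}

\begin{proof}
Let $Z$ be generated by finitely many finite conjugacy classes. Its centralizer $C$ is open, so $Z \cap C$ is a finitely generated abelian profinite group. For $U \lhd_o \Gamma$ contained in $C$,
$$\RG(\Gamma)[\Gamma : U] \leq d(U \cap Z) + d(UZ/Z) \leq d(Z \cap C) + d(\Gamma)\frac{[\Gamma : U]}{[UZ : U]}.$$
Since $\Gamma$ is infinite, shrinking $U$ gives $|Z| \leq d(\Gamma)/\RG(\Gamma)$. Thus $\Delta$ is finite. The rest follows because $\Gamma \to \Gamma/\Delta$ is finite-to-one, and is injective on all sufficiently small open subgroups.
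\end{proof}

\begin{lemma} \label{WordLem}
Let $\Gamma$ be a profinite group, and suppose that some nontrivial word vanishes on a nonempty open subset of $\Gamma^k$. Then there are $U_0 \lhd_o \Gamma$, distinct elements $h_1 = 1, h_2, \dots, h_r \in \Gamma$ with $r \geq 1$, and signs $\epsilon_i$, such that
\begin{equation} \label{IdEq}
({}^{h_1}v)^{\epsilon_1} \cdots ({}^{h_r}v)^{\epsilon_r} = 1 \quad \text{for all } v \in U_0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be a shortest such word. It is cyclically reduced, and we may assume that it involves the first variable $x$. The zero sets of shorter nontrivial words are closed and nowhere dense. So there are $g \in \Gamma^k$ and $U_0 \lhd_o \Gamma$ such that $\xi$ vanishes on $U_0g_1 \times \dots \times U_0g_k$, while no shorter nontrivial word vanishes at $g$.

Expanding $\xi(vg_1, g_2, \dots, g_k) = 1$ gives \eqref{IdEq}, where the $h_i$ are the values at $g$ of the prefixes of $\xi$ that end just before a letter $x$, or with a letter $x^{-1}$. As $\xi$ is cyclically reduced, any two of these prefixes differ by a nontrivial proper subword. So the $h_i$ are distinct. Conjugating the identity, we get $h_1 = 1$.
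\end{proof}

\subsection{Sections that require many generators}

We use the following results on finite groups. Let $L$ be a finite group whose unique minimal normal subgroup $N$ is nonabelian. Let $L_k$ be the group of $k$-tuples in $L^k$ whose coordinates are congruent modulo $N$.
\begin{enumerate}
\item[(F1)] If a finite group with no abelian minimal normal subgroup needs at least $3$ generators, and needs more than each of its proper quotients, then it is isomorphic to some $L_k$ \cite[Theorem 1.4]{DL}. Here $k \geq 2$, since $d(L) = \max\{2, d(L/N)\}$ \cite{LM}.
\item[(F2)] For $e \geq d(L)$, we have $d(L_k) \leq e$ if and only if $k \leq P|N|^e/|A|$. Here $A$ is the group of automorphisms of $L$ acting trivially on $L/N$, and $P$ is the probability that $e$ elements generate $L$, given that they generate $L/N$ \cite[Theorem 2.7]{DL}. Moreover, $P \geq 1/2$ \cite{DeL}.
\item[(F3)] If $M$ is a faithful irreducible module for a finite group $G$ over a prime field $\F_q$, then $|H^1(G,M)| < |M|$. Every finite simple group $S$ is $2$-generated, so $|\mathrm{Aut}(S)| \leq |S|^2$. For both, see \cite{AG}.
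\end{enumerate}

\begin{proposition} \label{CrownProp}
Let $U$ be a finitely generated profinite group with $D \defeq d(U) \geq 3$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There are a prime $q$ and a finite irreducible $\F_q[U]$-module $M$ with $\dim H^1(U,M) \geq (D-2)\dim M$.
\item[(b)] There are a nonabelian finite simple group $S$, an integer $m \geq 1$, and a finite quotient of $U$ with distinct minimal normal subgroups $N_1, \dots, N_k \cong S^m$, where $k \geq |S|^{m(D-4)}$. Each $N_j$ has a simple factor $S_j$, and all the $S_j$ have the same normalizer $U^*$ in $U$, of index $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $H$ be a finite quotient of $U$ of least order with $d(H) = D$. Suppose that $H$ has an abelian minimal normal subgroup $M$. Each of the $|M|^{D-1}$ lifts of a generating $(D-1)$-tuple of $H/M$ generates a proper supplement to $M$, hence a complement. Distinct lifts give distinct complements. So $|Z^1(H/M,M)| \geq |M|^{D-1}$, and (a) follows by inflation.

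Otherwise, (F1) gives $H \cong L_k$ with $N \cong S^m$ and $d(L) \leq D - 1$. By (F2), $k > |N|^{D-1}/(2|A|)$. The group $A$ acts faithfully on $N$. Its action on the $m$ simple factors commutes with the transitive action of $L$, so $|A| \leq m|\mathrm{Aut}(S)|^m \leq m|N|^2$. As $2m \leq |N|$, we get $k \geq |N|^{D-4}$. Take for $N_j$ and $S_j$ the copies, in the $j$th coordinate, of $N$ and of a fixed simple factor of $N$.
\end{proof}

\subsection{Free subgroups}

The random sampling in the abelian case below is borrowed from the bound of Katz and Trevisan \cite{KT} on locally decodable codes.

\begin{theorem} \label{NoIdThm}
Let $\Gamma$ be a finitely generated profinite group with positive rank gradient, and let $k \in \mathbb{N}$. Then no nontrivial word vanishes on a nonempty open subset of $\Gamma^k$.
\end{theorem}

\begin{proof}
Suppose otherwise. By Lemma \ref{FCLem}, we may assume that all nontrivial conjugacy classes of $\Gamma$ are infinite. Lemma \ref{WordLem} gives an identity \eqref{IdEq}, and $r \geq 2$ since $\Gamma$ is infinite. Put $d \defeq d(\Gamma)$ and $\rho \defeq \RG(\Gamma)$. Choose $\delta \in (0,1)$, then an integer $t$, and then $U_1 \lhd_o \Gamma$ contained in $U_0$, such that
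\begin{equation} \label{ConstEq}
r\delta + (1 - \delta^{r-1})^t \leq \frac{\rho}{2d}, \qquad t \geq \frac{4dr}{\rho}, \qquad \rho[\Gamma : U_1] > 4t.
\end{equation}
The centralizers of $h_2, \dots, h_r$ have Haar measure zero. So there are $u_1, \dots, u_t \in U_1$ such that for each $i \geq 2$, the conjugates ${}^{u_1}h_i, \dots, {}^{u_t}h_i$ are distinct. Choose $U \lhd_o \Gamma$, properly contained in $U_1$, such that they remain distinct modulo $U$, and such that
\begin{equation} \label{BigEq}
2^{\rho[\Gamma : U]/2 - 3} > r^t.
\end{equation}
We apply Proposition \ref{CrownProp} to $U$, and rule out both cases.

\medskip
\noindent\textit{The abelian case.} Let $M$ be as in (a). Let $B$ be the image of $\F_q[U]$ in the product of the endomorphism rings of the $\Gamma$-conjugates of $M$, and let $C \lhd_o \Gamma$ be the kernel of $U \to B^\times$. The algebra $B$ is semisimple, and as a left module it is a direct sum of conjugates of $M$. We claim that
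\begin{equation} \label{CohEq}
\dim H^1(U,B) \geq (d(U) - 2)\dim B, \qquad \dim H^1(U/C,B) \leq \dim B.
\end{equation}
The first inequality is clear. For the second, by (F3) and the inflation-restriction sequence, it suffices to show that $M$ is not a chief factor of $U/C$. If it were, it would be a chief factor of $U/C_U(M')$ for some conjugate $M'$ of $M$. An abelian chief factor centralizes itself, so $C_U(M)$ would properly contain $C_U(M')$. But these subgroups have the same index in $U$.

Let bars denote images in the finite group $\Gamma/[C,C]C^q$, and put $V \defeq \bar C$ and $n \defeq [U_1 : U] \geq 2$. Let $\fm$ be the kernel of $\F_q[\bar U] \to B$, let $I$ be the augmentation ideal of $\F_q[\bar U_1]$, and set
$$\cM \defeq I/\fm I.$$
The group $U_1$ acts on $\cM$ by left multiplication, and $\Gamma$ acts on it by conjugation. Since $I_V \subseteq \fm$, the map $\theta \colon V \to \cM$ given by $v \mapsto v - 1$ is linear. It commutes with conjugation, and $x\theta(v) = \theta({}^xv)$ for $x \in U_1$.

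As a $\bar U$-module, $I$ is the direct sum of $I_{\bar U}$ and a free module of rank $n-1$. Every cocycle $U \to B$ factors through $\bar U$, so
$$\dim \cM = \dim \mathrm{Hom}_U(I,B) = \dim Z^1(U,B) + (n-1)\dim B.$$
The quotient $\cM/\theta(V)$ is the module built in the same way from $U_1/C$. Hence \eqref{CohEq} gives
\begin{equation} \label{MDimEq}
\dim \cM \geq \rho[\Gamma : U]\dim B, \qquad \dim \cM/\theta(V) \leq 2n\dim B.
\end{equation}

Put $c_{il} \defeq ({}^{u_l}h_i)h_i^{-1} \in U_1$, and define linear maps $T_1, \dots, T_t$ on $\cM$ by
$$T_l(a) \defeq \sum_{i=1}^r \epsilon_i \, c_{il} \cdot {}^{h_i}a.$$
By \eqref{IdEq}, the element $\sum_i \epsilon_ih_i$ annihilates the $\Gamma$-module $V$, and so does its conjugate by $u_l$. Therefore $T_l$ vanishes on $\theta(V)$, and $\dim T_l\cM \leq 2n\dim B$.

The module $\cM$ is generated over $\F_q[\bar U_1]$ by elements $e_1, \dots, e_{d(U_1)}$. For $1 \leq i \leq r$ and a coset $X \in U_1/U$, let $\cM(i,X)$ be the span of all the $x \cdot {}^{h_i}e_j$ with $x \in X$. It has dimension at most $d(U_1)\dim B$, and $\cM = \sum_X \cM(1,X)$. Applying $T_l$ to $xe_j$ shows that
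\begin{equation} \label{RecEq}
\cM(1,X) \subseteq T_l\cM + \sum_{i=2}^r \cM(i, c_{il}\,{}^{h_i}X).
\end{equation}

Mark each pair $(i,X)$ with $i \geq 2$ independently, with probability $\delta$. Call $X$ \textit{recovered} if, for some $l$, all the $r-1$ pairs on the right of \eqref{RecEq} are marked. For fixed $X$, the $t(r-1)$ pairs involved are distinct, by the choice of the $u_l$ and of $U$. So $X$ fails to be recovered with probability $(1-\delta^{r-1})^t$. By \eqref{ConstEq}, for some marking the number of marked pairs plus the number of unrecovered cosets is at most $\rho n/(2d)$.

The space $\cM$ is the sum of the $T_l\cM$, the marked $\cM(i,X)$, and the $\cM(1,X)$ with $X$ unrecovered. Using \eqref{MDimEq} and $d(U_1) \leq d[\Gamma : U_1]$, we find that
$$\rho[\Gamma : U] \leq \frac{\dim \cM}{\dim B} \leq 2tn + \frac{\rho}{2}[\Gamma : U].$$
Thus $\rho[\Gamma : U_1] \leq 4t$, contrary to \eqref{ConstEq}.

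\medskip
\noindent\textit{The nonabelian case.} Let $S, m, N_j, S_j, U^*$ be as in (b). Refine a chief series of $\Gamma$ through $U$ to a chief series of $U$. By the Jordan--H\"older theorem for groups with operators, each $S_j$ is $U^*$-equivariantly isomorphic to a simple factor $S'_j$, normalized by $U^*$, of a nonabelian chief factor of $\Gamma$ lying below $U$.

Every simple factor $S'$ of such a chief factor is normalized by some $h_i$ with $i \geq 2$. Otherwise, for $1 \neq v \in S'$, the $S'$-component of the product in \eqref{IdEq} would be $v^{\pm 1}$. Applying this to $u_l^{-1}S'_ju_l$, we find indices $i(j,l) \geq 2$ such that $S'_j$ is normalized by
$$G_j \defeq \langle U^*, {}^{u_1}h_{i(j,1)}, \dots, {}^{u_t}h_{i(j,t)} \rangle.$$
There are at most $r^t$ distinct groups $G_j$. For each $j$, some value of $i(j,l)$ occurs at least $t/r$ times, so $[G_jU : U] \geq t/r$. Hence, by \eqref{ConstEq},
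$$d(G_j) \leq d[\Gamma : G_j] \leq \frac{dmr}{t}[\Gamma : U] \leq \frac{m\rho}{4}[\Gamma : U].$$

The action on $S'_j$ defines a homomorphism $G_j \to \mathrm{Aut}(S)$. For different $j$, the restrictions of these homomorphisms to $U^*$ have different kernels, since $S_j$ centralizes every $S_{j'}$ except itself. Counting homomorphisms, and using (b) and (F3), we get
$$|S|^{m(\rho[\Gamma : U] - 3)} \leq |S|^{m(d(U) - 4)} \leq r^t |S|^{m\rho[\Gamma : U]/2}.$$
This contradicts \eqref{BigEq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThirdRes}]
By Theorem \ref{NoIdThm}, the zero set of each of the countably many nontrivial words is closed and nowhere dense, both in $\Gamma^k$ and in $\Gamma^{\mathbb{N}}$. By Baire's theorem, a generic tuple, or a generic sequence, is a basis of an abstract free group. Since $\Gamma$ is countably based, a generic sequence is also dense in $\Gamma$.
\end{proof}

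\end{document}
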